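\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Op}{\mathop{\rm Op}\nolimits}

\begin{document}

\begin{center}
\bf PERIODIC SPECTRUM AND CAUCHY DATA FOR\\
SCHR\"ODINGER OPERATOR\\ WITH FORM-BOUNDED POTENTIAL
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{Abstract.}
Schr\"odinger operator is considered whose potential is a complex measure, with variation subordinate to the Laplacian in the sense of quadratic forms. In dimension four, for any relative bound below $1/\sqrt2$, it is proved that a periodic operator has no eigenvalues (its spectrum is absolutely continuous in the selfadjoint case) and that a potential in a bounded domain is determined by its Cauchy data. This covers the whole Kato class. In dimension three any relative bound below $1$ is admitted. In higher dimensions both theorems are extended from Morrey exponents above $(d-1)/2$ to an endpoint class with exponent $(d-2)/2$.

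\bigskip

\begin{center}
\bf \S\,1. Introduction
\end{center}

Two basic theorems about the operator $L=-\Delta+V$ in $\mathbb R^d$, $d\geqslant3$, rest on the same fact: a regular potential becomes a small perturbation once a large imaginary vector is added to the momentum. One is the theorem of Thomas [1] that a periodic operator has no eigenvalues. The other is the theorem of Sylvester and Uhlmann [2] that a potential in a bounded domain is determined by the Cauchy data of the solutions.

Operator $L$ itself is defined as soon as $|V|$ is form-bounded with respect to $-\Delta$ with relative bound less than one. It is natural to ask whether these theorems require anything more than such subordination. For the periodic problem the search for the least restrictive hypotheses is reviewed in [3] and [4]. Shen treated potentials from ${\rm L}_{d/2}$ in [5], the Kato class for $d\leqslant3$ in [6], and Morrey classes with exponent $p>(d-1)/2$ in [7]. Danilov [8] admitted, for $d=3$, all functions whose modulus has form bound zero. For $d=4$ he needed relative bound zero in the operator sense, which forces $V\in{\rm L}_{2,\rm loc}$. Thus the form-bounded case, and even the Kato class, were left open in dimension four.

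For the inverse problem uniqueness is known in ${\rm L}_{d/2}$ (Lavine and Nachman, see [9]) and for small potentials from Morrey classes with $p>(d-1)/2$ (Chanillo [10]). Potentials of class $W^{-1,d}$, $d=3,4$, arise in Haberman's work [11] on the conductivity equation, and $\delta$-interactions on Lipschitz hypersurfaces are treated in [12].

In dimension three the Green function with complex momentum is dominated pointwise by a multiple of the Newton kernel (cf. [13]). In dimension four this fails, since the ratio of the two kernels is unbounded near the direction of the imaginary momentum. We show that the domination survives for quadratic forms. The offending term is the Hilbert transform of a positive definite kernel which is itself dominated by the Newton kernel, and the Cauchy inequality removes the Hilbert transform. This settles both problems for potentials of form bound zero in dimension four, with an explicit margin. The same device improves the known results in all higher dimensions.

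Theorems 1 and 2 are formulated and compared with earlier work in \S\,2. Section 3 introduces the Green operator on a torus. The main estimate is obtained in \S\,4 for $d=3,4$ (statement 1) and in \S\,5 for $d\geqslant5$ (statement 2). Sections 6 and 7 deduce the two theorems from it.

\bigskip

\begin{center}
\bf \S\,2. Statement of main results
\end{center}

A {\it potential} is a complex Radon measure $V$ on $\mathbb R^d$ which is either periodic with respect to a lattice of full rank or compactly supported. Its variation is denoted by $|V|$. For $d\geqslant5$ potentials are assumed to be locally integrable functions.

\medskip

{\bf Definition 1.} {\it For $d=3,4$ let $\alpha(V)$ be the form bound of $|V|$, i.e. the infimum of those $a>0$ for which
\begin{equation}
\int|u|^2\,d|V|\ \leqslant\ a\,\|\nabla u\|^2+b\,\|u\|^2,\qquad u\in{\rm C}_0^\infty(\mathbb R^d),
\label{form}
\end{equation}
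holds with some $b>0$. For $d\geqslant5$ put $s=(d-2)/2$ and
$$
\alpha(V)=\lim_{n\to\infty}\|W_nKW_n\|^{1/s},\qquad W_n=|V|^{s/2}\,{\bf 1}_{\{|V|>n\}},
$$
where $K$ is the convolution with $|x|^{-2}{\bf 1}_{\{|x|<1\}}$ in ${\rm L}_2(\mathbb R^d)$.}

\medskip

The quantity $\alpha(V)$ does not change under rigid motions or when a bounded function is added to $V$. We set
$$
\alpha_3=1,\qquad \alpha_4=1/\sqrt2 .
$$
For $d\geqslant5$ a constant $\alpha_d>0$ depending only on $d$ is fixed in \S\,5. In every dimension the condition $\alpha(V)<\alpha_d$ implies (\ref{form}) with some $a<1$, so that $L=-\Delta+V$ is defined as a sum of forms.

\medskip

{\bf Theorem 1.} {\it Let $V$ be a periodic potential in $\mathbb R^d$, $d\geqslant3$, with $\alpha(V)<\alpha_d$. Then $L$ has no eigenvalues. If $V$ is real, the spectrum of $L$ is purely absolutely continuous.}

\medskip

Now let $\Omega$ be a bounded Lipschitz domain, and let $V$ satisfy (\ref{form}) and $|V|(\mathbb R^d\setminus\Omega)=0$. The symmetric bilinear form
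$$
h_V(u,v)=\int_\Omega\nabla u\cdot\nabla v\,dx+\int_\Omega uv\,dV
$$
is bounded on $H^1(\Omega)$. A function $u\in H^1(\Omega)$ is a {\it solution} if $h_V(u,\cdot)$ vanishes on $H^1_0(\Omega)$. This functional is then the weak normal derivative of $u$. The pairs $\big(u|_{\partial\Omega},h_V(u,\cdot)\big)$, with $u$ running over all solutions, form the set ${\cal C}(V)$ of {\it Cauchy data}.

\medskip

{\bf Theorem 2.} {\it Let potentials $V_1,V_2$ be concentrated in $\Omega\subset\mathbb R^d$, $d\geqslant3$, and let $\alpha(V_j)<\alpha_d$ for $j=1,2$. If ${\cal C}(V_1)={\cal C}(V_2)$, then $V_1=V_2$.}

\medskip

{\bf Corollary 1.} {\it Both theorems apply

{\rm(a)} for $d=3,4$, to all measures of the Kato class, in particular to all measures with $|V|(B(x,R))\leqslant cR^{\,d-2+\epsilon}$ for $R\leqslant1$, where $c,\epsilon>0$ are arbitrary;

{\rm(b)} for $d\geqslant5$ and $(d-2)/2<p\leqslant d/2$, to all functions for which
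$$
\limsup_{R\to0}\ \sup_x\ R^2\bigg(R^{-d}\int_{B(x,R)}|V|^p\bigg)^{1/p}
$$
is less than a positive constant depending only on $d$ and $p$.}

\medskip

Indeed, Kato measures have form bound zero. In case (b) split the kernel of $K$ at a small radius. The inner part is estimated by the Fefferman--Phong inequality for Riesz potentials (see [14]): for $U\geqslant0$ and $q>1$,
$$
\big\|U^{1/2}(-\Delta)^{-s}U^{1/2}\big\|\leqslant c\,\sup_{x,R}R^{2s}\Big(R^{-d}\int_{B(x,R)}U^q\Big)^{1/q}.
$$
It is applied with $q=p/s$ to the restrictions of $|V|^s$ to small balls. The contribution of the outer part tends to zero as $n\to\infty$.

For $d=4$ theorem 1 replaces the operator bound of [8] by a form bound, and no integrability beyond ${\rm L}_1$ is required. For $d=3$ it extends the result of [8] for electric potentials to measures and to the whole range $\alpha(V)<1$ in which the form sum is guaranteed to exist. For $d\geqslant5$ corollary 1 lowers the exponent $(d-1)/2$ of [7] and [10].

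When $d=3,4$, theorem 2 allows potentials carried by fractal sets of any dimension above $d-2$, whereas a positive measure of class $W^{-1,d}$ cannot live on a set of dimension below $d-d/(d-1)$. On the other hand, $W^{-1,d}$ contains distributions which are not measures, and these are not treated here.

The exponent $(d-2)/2$ first appeared in the unique continuation theorems of Wolff [15] and of Ruiz and Vega [16]. They concern Morrey classes with $p>(d-2)/2$, and their Euclidean Carleman inequalities are the closest predecessors of statement 2. Classes defined through a power of $|V|$ and the same power of the Laplacian were introduced, with exponent $(d-1)/2$, by Kinzebulatov and Shartser [17]. We also use the domination of the three-dimensional resolvent by the Newton kernel as in [18], interpolation of complex powers of the symbol as in [19], and H\"ahner's construction [20] of exponentially growing solutions on a torus.

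We do not claim that the constant $1/\sqrt2$ is optimal. For $d\geqslant5$ our hypothesis is stronger than form-boundedness, and nothing is asserted about general form-bounded potentials in those dimensions.

\bigskip

\begin{center}
\bf \S\,3. Green operator on the torus
\end{center}

Write $x=(t,y)$ and $\xi=(\sigma,\eta)$ with $y,\eta\in\mathbb R^{d-1}$, and put $r=|y|$. Let $\Gamma$ be a lattice containing a vector $le_1$, $l>0$. Set $\mathbb T=\mathbb R^d/\Gamma$, $\theta=\pi/l$, and denote by $\rho(x)$ the distance from $x$ to $\Gamma$.

If $V$ is periodic, $\Gamma$ is its lattice of periods in suitably rotated coordinates. If $V$ is compactly supported, $\Gamma=l\mathbb Z^d$ with $l$ so large that the unit neighbourhood of the support lies inside one fundamental cube. In both cases $\mu=|V|$ is regarded as a finite measure on $\mathbb T$. Throughout \S\S\,3--5 we assume that $\alpha=\alpha(V)<\infty$.

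\medskip

{\bf Lemma 1.} {\it For $d=3,4$ inequality {\rm(\ref{form})} holds on $\mathbb T$ for every $a>\alpha$. For $d\geqslant5$ and any constant $c\geqslant0$ the convolution $K_c$ with $\rho^{-2}+c$ satisfies
\begin{equation}
\limsup_{n\to\infty}\|W_nK_cW_n\|_{{\rm L}_2(\mathbb T)}\leqslant\alpha^s,
\label{tail}
\end{equation}
and {\rm(\ref{form})} holds on $\mathbb T$ and on $\mathbb R^d$ for every $a>c_d\alpha$.}

\medskip

{\bf Proof.} Let $d=3,4$. In the periodic case apply (\ref{form}) to $\chi(x/R)u(x)$ with $u$ periodic and $\chi\in{\rm C}_0^\infty$, and let $R\to\infty$. In the compactly supported case use a fixed cutoff $0\leqslant\chi\leqslant1$ equal to one near the support.

Let $d\geqslant5$ and take $n$ with $\|W_nKW_n\|<\infty$. Testing this operator on truncations of $W_n$ restricted to small balls shows that $W_n\in{\rm L}_2(\mathbb T)$. Hence $\|W_n\|_2\to0$, and a bounded kernel contributes nothing to (\ref{tail}). For small $\delta$ the contribution of $\rho^{-2}{\bf 1}_{\{\rho<\delta\}}$ does not exceed $\|W_nKW_n\|$. This is obvious for compact support, and in the periodic case it follows by testing on periodic functions cut off to large cubes. Thus (\ref{tail}) is proved.

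The kernel of $(1-\Delta)^{-s}$ on $\mathbb T$ is comparable with $\rho^{-2}$ and is at most $c_d(\rho^{-2}+c_\Gamma)$. The Heinz inequality gives
$$
\big\|W_n^{1/s}(1-\Delta)^{-1/2}\big\|^{s}\leqslant\big\|W_n(1-\Delta)^{-s/2}\big\| .
$$
Together with (\ref{tail}) this yields (\ref{form}) on $\mathbb T$. A quadratic partition of unity transfers it to $\mathbb R^d$.

\medskip

The same comparison of kernels shows that for compactly supported $V$ and $d\geqslant5$ the finiteness of $\alpha(V)$ is equivalent to the inequality $\int|V|^s|u|^2\leqslant c\|u\|^2_{H^s(\mathbb T)}$. Consequently, in every dimension, $\alpha(|V_1|+|V_2|)$ is finite for compactly supported potentials with finite $\alpha(V_1)$ and $\alpha(V_2)$.

By lemma 1 the restriction of smooth functions extends to a bounded operator $J:H^1(\mathbb T)\to{\rm L}_2(\mu)$. Its adjoint is $J^*f=f\mu\in H^{-1}(\mathbb T)$. For a symbol $m(\xi)$ define
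$$
\Op(m)\,e^{in\cdot x}=m(n+\theta e_1)\,e^{in\cdot x},\qquad n\in\Gamma^*,
$$
where $\Gamma^*$ is the dual lattice. Only the values $\sigma\in\theta(2\mathbb Z+1)$ occur, so that $|\sigma|\geqslant\theta$. If $m=O(|\xi|^{-2})$, then
$$
[m]=J\Op(m)J^*
$$
is a bounded operator in ${\rm L}_2(\mu)$.

For $\tau\geqslant1$ put
$$
P=(\xi+i\tau e_1)^2=|\xi|^2-\tau^2+2i\tau\sigma,\qquad Q=|\eta|^2+(|\sigma|-i\tau)^2 .
$$
Then $|P|=|Q|\geqslant2\tau\theta$. The letter $G$ stands for either of the symbols $1/P$, $1/\overline P$. Write $1/Q=A+iB$ with real $A,B$. Then
\begin{equation}
B=\frac{2\tau|\sigma|}{|P|^2}\geqslant0,\qquad G=A\mp i\,({\rm sign}\,\sigma)\,B,\qquad |G|^2\leqslant\frac{B}{2\tau\theta}.
\label{symbols}
\end{equation}

\medskip

{\bf Lemma 2.} {\it For $f,g\in{\rm L}_2(\mu)$ one has}
\begin{gather}
|([G]f,g)|\leqslant\big(\big[\,|G|\,\big]f,f\big)^{1/2}\big(\big[\,|G|\,\big]g,g\big)^{1/2},
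\label{cs1}\\
|([G]f,g)|\leqslant|([A]f,g)|+([B]f,f)^{1/2}([B]g,g)^{1/2}.
\label{cs2}
\end{gather}

{\bf Proof.} Up to normalization, $([m]f,g)$ is the sum over $\Gamma^*$ of the terms $m(n+\theta e_1)\,\widehat{f\mu}(n)\,\overline{\widehat{g\mu}(n)}$. The Cauchy inequality with weight $|G|$ gives (\ref{cs1}). To get (\ref{cs2}), use (\ref{symbols}) and apply the Cauchy inequality with weight $B$ to the term containing ${\rm sign}\,\sigma$.

\medskip

Kernels will be computed on the cylinder $Z=(\mathbb R/l\mathbb Z)\times\mathbb R^{d-1}$. Let $k_\sigma(y)$ be the inverse Fourier transform of $m(\sigma,\cdot)$ and put
\begin{equation}
k(t,y)=\frac1l\sum_{\sigma\in\theta(2\mathbb Z+1)}e^{i(\sigma-\theta)t}\,k_\sigma(y).
\label{cyl}
\end{equation}
In all cases below this series converges absolutely for $y\ne0$, and $k\in{\rm L}_1(Z)$. Comparing Fourier coefficients, we see that $\Op(m)$ is the convolution with the periodization of $k$ over $\Gamma/l\mathbb Ze_1$. We call $k$ the {\it cylinder kernel} of $m$.

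\medskip

{\bf Definition 2.} {\it A bounded measurable function $\varepsilon(\tau)\geqslant0$, $\tau\geqslant1$, is negligible if $T^{-1}\int_1^T\varepsilon(\tau)\,d\tau\to0$ as $T\to\infty$.}

\medskip

Sums and positive powers of negligible functions are negligible. Any finite family of them tends to zero along a common sequence $\tau\to\infty$. Our aim is to prove that, with a negligible $\varepsilon$,
\begin{equation}
\|[G]\|\leqslant\frac{\alpha}{\alpha_d}+\varepsilon(\tau),\qquad
\|[G]f\|_{{\rm L}_2(\mu)}\leqslant\varepsilon(\tau)\quad\mbox{whenever }|f|\leqslant1 .
\label{main}
\end{equation}
The quantities to be estimated are continuous in $\tau$. It therefore suffices to prove (\ref{main}) with an arbitrarily small constant added to the right-hand sides, the function $\varepsilon$ being allowed to depend on this constant.

\bigskip

\begin{center}
\bf \S\,4. Dimensions three and four
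\end{center}

Let $N(x)$ be the Newton kernel, equal to $(4\pi|x|)^{-1}$ for $d=3$ and to $(2\pi|x|)^{-2}$ for $d=4$. For small $\delta$ denote by $N_\delta$ the integral operator in ${\rm L}_2(\mu)$ whose kernel is $N(x-x')$ at distances less than $\delta$ and zero otherwise.

\medskip

{\bf Lemma 3.} {\it {\rm(a)} One has $\lim_{\delta\to0}\|N_\delta\|\leqslant\alpha$ and $\lim_{\delta\to0}\|N_\delta1\|_{{\rm L}_2(\mu)}=0$.

{\rm(b)} The measure $\mu$ vanishes on Borel sets of $\sigma$-finite $(d-2)$-dimensional Hausdorff measure.

{\rm(c)} Let $m=O(|\xi|^{-2})$, and let $\Op(m)$ be the convolution with a function $\tilde k=O(\rho^{2-d})$ continuous outside the origin. Then $[m]$ is the integral operator with kernel $\tilde k(x-x')$.}

\medskip

{\bf Proof.} Take $a>\alpha$, the corresponding $b$ from lemma 1, and let $E$ be the kernel of $(-\Delta+b/a)^{-1}$ on $\mathbb T$. It is positive, and $E/N\to1$ at the origin. By (\ref{form}) we have $\|J(-\Delta+b/a)^{-1}J^*\|\leqslant a$. Hence the smooth kernels $e^{h\Delta}E$, $h>0$, define operators of norm at most $a$ in ${\rm L}_2(\mu)$. By Fatou's lemma so does $E$, with $E(0)=+\infty$.

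This gives the first limit in (a) and shows that $\mu$ has finite Newtonian energy. The second limit follows by dominated convergence. Sets of finite $(d-2)$-dimensional measure have zero Newtonian capacity (see [21], Ch.\,8), which proves (b).

Assertion (c) is evident for the smooth kernels $e^{h\Delta}\tilde k$. They are bounded by $c\,e^{h\Delta}E\leqslant c\,e^{hb/a}E$, so we may let $h\to0$ in the sesquilinear forms.

\medskip

Let $k^0$ be the cylinder kernel of $|\xi|^{-2}$. Then $e^{i\theta t}k^0$ is the antiperiodic fundamental solution of the Laplacian. It is smooth outside $l\mathbb Ze_1$, and near the origin it differs from $N$ by a harmonic function. The terms of (\ref{cyl}) are Yukawa kernels with masses $|\sigma|\geqslant\theta$. Consequently $|k^0|$ is even and
\begin{equation}
|k^0(x)|/N(x)\to1\quad(x\to0),\qquad |k^0(x)|\leqslant c\,e^{-\theta r}\quad(r\geqslant1).
\label{k0}
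\end{equation}

\medskip

{\bf Lemma 4.} {\it For $d=3$ the cylinder kernel of $|G|$ is $J_0(\tau r)\,k^0$, where $J_0$ is the Bessel function. For $d=4$ the cylinder kernels of $A$ and $B$ are $\cos(\tau r)\,k^0$ and $\sin(\tau r)\,k^0$.}

\medskip

{\bf Proof.} For $d=3$ the mean of $(\sigma^2+|\eta-\omega|^2)^{-1}$ over the circle $|\omega|=\tau$ equals
$$
\frac1{2\pi}\int_0^{2\pi}\frac{d\varphi}{|\xi|^2+\tau^2-2\tau|\eta|\cos\varphi}
=\Big((|\xi|^2+\tau^2)^2-4\tau^2|\eta|^2\Big)^{-1/2}=\frac1{|P|}.
$$
The shift by $\omega$ multiplies $k^0$ by $e^{i\omega\cdot y}$, and the mean of this factor is $J_0(\tau r)$.

For $d=4$ the variable $\eta$ is three-dimensional. The inverse Fourier transform of $1/Q$ in $\eta$ is therefore $e^{i\tau r}e^{-|\sigma|r}/(4\pi r)$. Thus $1/Q$ and $1/\overline Q$ have cylinder kernels $e^{i\tau r}k^0$ and $e^{-i\tau r}k^0$.

\medskip

For $d=4$ these kernels do not decay as $\tau\to\infty$, and their oscillation has to be used. Let ${\cal F}$ be a bounded fundamental cell of $\Gamma$.

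\medskip

{\bf Lemma 5.} {\it Let $d=4$, $\gamma\in\mathbb R^3$, and let $b$ be a bounded Borel function on ${\cal F}\times{\cal F}$. Then the norm in ${\rm L}_2(\mu)$ of the operator $T_\tau$ with kernel $b(x,x')\,e^{\pm i\tau|y-y'-\gamma|}$ is a negligible function of $\tau$.}

\medskip

{\bf Proof.} Estimating $T_\tau^*T_\tau$ by its Hilbert--Schmidt norm we get
$$
\|T_\tau\|^4\leqslant\iint\bigg|\int\overline{b(x,x')}\,b(x,x'')\,e^{\mp i\tau\varphi(y)}\,d\mu(x)\bigg|^2d\mu(x')\,d\mu(x''),
$$
where $\varphi(y)=|y-y'-\gamma|-|y-y''-\gamma|$. Let $\bar\mu$ be the image of $\mu|_{\cal F}$ under the projection $x\mapsto y$. Suppose that all level sets of $\varphi$ are $\bar\mu$-null. Then the inner integral is the Fourier transform of a measure without atoms on the line, and by Wiener's theorem the mean in $\tau$ of its squared modulus tends to zero. By dominated convergence it remains to show that this supposition is true for almost all pairs $(y',y'')$.

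By lemma 3(b), $\bar\mu$ vanishes on real algebraic sets of dimension at most one. In particular it has no atoms, and we may assume $y'\ne y''$. Each level set of $\varphi$ is contained in a line, or in the bisector plane of $y'+\gamma$ and $y''+\gamma$, or in a two-sheeted hyperboloid of revolution with foci at these points.

Two distinct surfaces from the family of all planes and all such hyperboloids intersect in an algebraic set of dimension at most one. Hence only countably many of them have positive $\bar\mu$-measure. A hyperboloid determines its foci, and a bisector plane together with $y'$ determines $y''$. Since $\bar\mu$ has no atoms, each of these countably many surfaces arises only from a null set of pairs.

\medskip

{\bf Statement 1.} {\it Estimates {\rm(\ref{main})} hold for $d=3$ and $d=4$.}

\medskip

{\bf Proof.} By lemmas 3(c) and 4 the operators on the right of (\ref{cs1}) for $d=3$, and of (\ref{cs2}) for $d=4$, are integral operators. Split their cylinder kernels into an inner part, supported in $|x|<\delta$, and an outer part.

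{\it The outer parts have negligible norms.} For $d=3$ the periodized outer kernel is bounded uniformly in $\tau$ by (\ref{k0}). As $\tau\to\infty$ it tends to zero unless $x-x'$ lies on the image of the line $\mathbb Re_1$ in $\mathbb T$. Such pairs form a null set by lemma 3(b), so the Hilbert--Schmidt norm tends to zero. For $d=4$ the periodized outer kernels are series of kernels of the type considered in lemma 5. By (\ref{k0}) these series converge in the supremum norm, uniformly in $\tau$.

Below $o(1)$ denotes a quantity which tends to zero with $\delta$ and is independent of $\tau,f,g$. Negligible functions are denoted by $\varepsilon_\delta$.

{\it The first estimate for $d=3$.} Since $|J_0|\leqslant1$, relations (\ref{cs1}) and (\ref{k0}) give
$$
\|[G]\|\leqslant\big\|\big[\,|G|\,\big]\big\|\leqslant(1+o(1))\|N_\delta\|+\varepsilon_\delta(\tau).
$$
It remains to use lemma 3(a).

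{\it The first estimate for $d=4$.} Let $\|f\|=\|g\|=1$ and $F=(|f|^2+|g|^2)^{1/2}$. By (\ref{cs2}),
$$
|([G]f,g)|\leqslant|([A]f,g)|+\tfrac12([B]f,f)+\tfrac12([B]g,g).
$$
Mark the values at $x'$ by a prime and write $r=|y-y'|$. After symmetrization in $x,x'$ the inner parts contribute at most
\begin{multline*}
\frac{1+o(1)}2\iint N_\delta(x-x')\Big\{|\cos\tau r|\big(|f||g'|+|g||f'|\big)\\
+|\sin\tau r|\big(|f||f'|+|g||g'|\big)\Big\}\,d\mu(x)\,d\mu(x').
\end{multline*}
Each of the two round brackets is at most $FF'$. Moreover $|\cos|+|\sin|\leqslant\sqrt2$ and $\|F\|^2=2$. Therefore
$$
\|[G]\|\leqslant\sqrt2\,(1+o(1))\|N_\delta\|+\varepsilon_\delta(\tau),
$$
and lemma 3(a) applies again.

{\it The second estimate.} Let $|f|\leqslant1$. Let $m=|G|$ if $d=3$, and $m=A$ or $m=B$ if $d=4$. The same splitting shows that $[m]$ is bounded uniformly in $\tau$ and that
$$
\|[m]f\|\leqslant2\|N_\delta1\|+\varepsilon_\delta(\tau)=o(1)+\varepsilon_\delta(\tau).
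$$
Now take the supremum over $\|g\|=1$ in (\ref{cs1}) or (\ref{cs2}) respectively.

\bigskip

\begin{center}
\bf \S\,5. Higher dimensions
\end{center}

In this section $d\geqslant5$ and $s=(d-2)/2$. Constants denoted by $c_d$ depend only on $d$. The values of $Q$ lie in the lower half-plane, and we use the principal branch of its powers.

\medskip

{\bf Lemma 6.} {\it For $z=s+i\beta$, $\beta\in\mathbb R$, the convolution kernel of $\Op(Q^{-z})$ is bounded in modulus by
$$
e^{c_d(1+|\beta|)}\big(\rho^{-2}+c_\Gamma\big),
$$
where the constants do not depend on $\tau$ or $\beta$.}

\medskip

{\bf Proof.} We write $M$ for various quantities of the form $e^{c_d(1+|\beta|)}$. Put $\nu=(d-1)/2-z=1/2-i\beta$ and $\phi_\nu(\zeta)=\zeta^\nu K_\nu(\zeta)$, where $K_\nu$ is the Macdonald function. The formula for the Bessel potential $(|\eta|^2+\kappa^2)^{-z}$ in $\mathbb R^{d-1}$ extends analytically to ${\rm Re}\,\kappa>0$. For $\kappa=|\sigma|-i\tau$ it gives
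$$
k_\sigma(y)=\frac{2^{1-z}}{(2\pi)^{(d-1)/2}\,\Gamma(z)}\ r^{-2\nu}\,\phi_\nu\big(r|\sigma|-i\tau r\big).
$$
For ${\rm Re}\,\zeta>0$ we have the classical identities
\begin{gather*}
\phi_\nu(\zeta)=\frac{\sqrt\pi\,2^{-\nu}}{\Gamma(\nu+1/2)}\,e^{-\zeta}\int_0^\infty e^{-v}\,v^{\nu-1/2}(v+2\zeta)^{\nu-1/2}\,dv,\\
\phi_\nu'(\zeta)=-\zeta^{2\nu-1}\phi_{1-\nu}(\zeta).
\end{gather*}
Both $\nu$ and $1-\nu$ have real part $1/2$, so $|\phi_\nu|+|\phi_\nu'|\leqslant Me^{-{\rm Re}\,\zeta}$. Put $\psi(u)=\phi_\nu(u-i\tau r)$ for $u>0$. Cauchy's estimates for $\phi_\nu'$ in discs of radius $u/2$ yield
$$
|\psi(u)|\leqslant Me^{-u},\qquad |\psi^{(j)}(u)|\leqslant Mu^{1-j}e^{-u/2},\quad j=1,2,3 .
$$

We claim that
\begin{equation}
I(\lambda):=\int_0^\infty\psi(u)\cos\lambda u\,du\qquad\mbox{satisfies}\qquad|I(\lambda)|\leqslant\frac M{1+\lambda^2}.
\label{cos}
\end{equation}
This is clear for $|\lambda|\leqslant1$. For $\lambda>1$ write $I(\lambda)=-\lambda^{-1}\int_0^\infty\psi'(u)\sin\lambda u\,du$. In the last integral the interval $(0,1/\lambda)$ contributes at most $M/\lambda$. After two integrations by parts the rest is bounded by
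$$
\lambda^{-1}|\psi'(1/\lambda)|+\lambda^{-2}|\psi''(1/\lambda)|+\lambda^{-2}\int_{1/\lambda}^\infty|\psi'''|\,du\ \leqslant\ M/\lambda .
$$
This proves (\ref{cos}).

It follows that the inverse Fourier transform of $k_\sigma(y)$ in $\sigma\in\mathbb R$ has modulus at most $Mr^{-2}|I(t/r)|\leqslant M|x|^{-2}$. By Poisson's formula the cylinder kernel (\ref{cyl}) satisfies
$$
|k(x)|\leqslant M\sum_{j\in\mathbb Z}|x+jle_1|^{-2}.
$$
For $r\geqslant1$ direct summation of (\ref{cyl}) also gives $|k(x)|\leqslant c_\Gamma Me^{-\theta r}$. Periodization completes the proof.

\medskip

{\bf Statement 2.} {\it For every $d\geqslant5$ there is $\alpha_d>0$ such that estimates {\rm(\ref{main})} hold.}

\medskip

{\bf Proof.} Put $w=|V|^{1/2}$ and $w_n=w{\bf 1}_{\{|V|>n\}}$, so that $W_n=w_n^s$. Multiplication by $w$ embeds ${\rm L}_2(\mu)$ isometrically in ${\rm L}_2(\mathbb T)$ and turns $[m]$ into $w\Op(m)w$.

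Let $0\leqslant v\leqslant w_n$ be a simple function, and set $v^z=0$ where $v=0$. Consider the bounded analytic family
$$
T_z=e^{z^2}\,v^z\Op(Q^{-z})\,v^z,\qquad 0\leqslant{\rm Re}\,z\leqslant s .
$$
On the line ${\rm Re}\,z=0$ its norm is bounded by an absolute constant, because $|Q^{-i\beta}|\leqslant e^{\pi|\beta|}$. On the line ${\rm Re}\,z=s$ lemma 6 bounds it by $c_d\|W_nK_{c_\Gamma}W_n\|$. Apply the three lines theorem at $z=1$ and let $v$ increase to $w_n$. The passage to the limit is justified since $vf\to w_nf$ in $H^{-1}(\mathbb T)$ for each $f\in{\rm L}_2(\mathbb T)$. In view of (\ref{tail}) we obtain
$$
\|w_n\Op(1/Q)w_n\|\leqslant a_n,\qquad \limsup_{n\to\infty}a_n\leqslant c_d\,\alpha ,
$$
with $a_n$ independent of $\tau$.

Taking real and imaginary parts, we have the same bound for $w_n\Op(A)w_n$ and $w_n\Op(B)w_n$. Now use (\ref{cs2}) for the measure $w_n^2\,dx$, and the last relation in (\ref{symbols}). They give
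$$
\|w_n\Op(G)w_n\|\leqslant2a_n,\qquad
\|w_n\Op(G)\|^2=\|\Op(G)w_n\|^2\leqslant\frac{a_n}{2\tau\theta}.
$$
The function $w-w_n$ is bounded and $\|\Op(G)\|\leqslant(2\tau\theta)^{-1}$. Hence $\|w\Op(G)\|\to0$ as $\tau\to\infty$, and
$$
\limsup_{\tau\to\infty}\|[G]\|\leqslant2a_n\quad\mbox{for all large }n .
$$
This proves the first estimate in (\ref{main}) for any $\alpha_d\leqslant1/(2c_d)$. We take $\alpha_d$ so small that, in addition, $\alpha<\alpha_d$ implies (\ref{form}) with $a<1$. This is possible by lemma 1.

Finally, for $|f|\leqslant1$,
$$
\|w\Op(G)w^2f\|_2\leqslant\|[G]\|\,\|w_n\|_2+n\,|\mathbb T|^{1/2}\,\|w\Op(G)\| .
$$
For large $n$ the first term is small uniformly in $\tau$. For fixed $n$ the second term tends to zero as $\tau\to\infty$.

\bigskip

\begin{center}
\bf \S\,6. Spectrum of the periodic operator
\end{center}

{\bf Proof of theorem 1} follows the scheme of Thomas [1]. Subtracting a constant from $V$ does not change $\alpha(V)$, so it is enough to show that zero is not an eigenvalue. Choose coordinates in which one of the periods has the form $le_1$. For $\kappa\in\mathbb C^d$ consider
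$$
L(\kappa)=(-i\nabla+\kappa)^2+V:\ H^1(\mathbb T)\to H^{-1}(\mathbb T).
$$
The form bound of $|V|$ is less than one, so $L(0)+c$ is coercive for large $c$. The operator $L(\kappa)$ differs from it by a compact one. Thus $L(\kappa)$ is a polynomial family of Fredholm operators of index zero. The set of those $\kappa$ for which it has a kernel is locally the zero set of a holomorphic function. This set either coincides with $\mathbb C^d$ or meets $\mathbb R^d$ in a set of measure zero.

Suppose that $Lu=0$ with $0\ne u\in H^1(\mathbb R^d)$. The Floquet--Gelfand transform of $u$ provides nonzero elements of $\ker L(\kappa)$ for a set of real $\kappa$ of positive measure. Hence the kernel is nontrivial for all complex $\kappa$.

Take $\kappa=(\theta+i\tau)e_1$ and write $V=v\mu$ with $|v|=1$. Then $L(\kappa)=\Op(P)+J^*vJ$. A nonzero element $\phi$ of its kernel satisfies
$$
\phi=-\Op(1/P)\,J^*v\,J\phi .
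$$
Therefore $J\phi\ne0$ and $J\phi=-[1/P]\,v\,J\phi$. So $\|[1/P]\|\geqslant1$ for every $\tau\geqslant1$. Since $\alpha<\alpha_d$, this contradicts (\ref{main}).

If $V$ is real, $L$ is the direct integral of a real-analytic family of selfadjoint operators with compact resolvents. Such an integral has no singular continuous spectrum (see [3] and [22]). The theorem is proved.

\bigskip

\begin{center}
\bf \S\,7. Determination of the potential by Cauchy data
\end{center}

{\bf Proof of theorem 2.} Let $u_1,u_2$ be solutions for $V_1,V_2$. Let $\tilde u$ be a solution for $V_2$ with the same Cauchy data as $u_1$. Since $\tilde u-u_1\in H^1_0(\Omega)$, we have
$$
h_{V_1}(u_1,u_2)=h_{V_2}(\tilde u,u_2)=h_{V_2}(u_1,u_2),
$$
that is,
\begin{equation}
\int u_1u_2\,d(V_1-V_2)=0 .
\label{orth}
\end{equation}

Fix $\kappa\in\mathbb R^d$ and choose coordinates in which $e_1$ and $e_2$ are orthogonal to $\kappa$. Take $\Gamma=l\mathbb Z^d$ with $l$ so large that the unit neighbourhood of $\overline\Omega$ lies inside a fundamental cube. Put $\mu_j=|V_j|$ and $\mu=\mu_1+\mu_2$. By the remark after lemma 1, statements 1 and 2 apply to all three measures; we indicate the measure by a subscript in $[G]$. Let $\tau\to\infty$ along a sequence on which all the negligible functions in (\ref{main}) for these measures tend to zero.

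Set $G_1=1/P$, $G_2=1/\overline P$ and
$$
\omega_{1,2}=\kappa/2\pm\big(\tau^2-|\kappa|^2/4\big)^{1/2}e_2,\qquad f_j=e^{i\omega_j\cdot x-i\theta t}.
$$
The functions $e^{\mp\tau t+i\omega_j\cdot x}$ are harmonic, because $\omega_j\perp e_1$ and $|\omega_j|=\tau$. Hence
$$
u_1=e^{(i\theta-\tau)t}(f_1+\phi_1),\qquad u_2=e^{(i\theta+\tau)t}(f_2+\phi_2)
$$
are solutions in $\Omega$ for $V_1$ and $V_2$, provided that $\phi_j\in H^1(\mathbb T)$ satisfy
\begin{equation}
\phi_j=-\Op(G_j)\big((f_j+\phi_j)V_j\big).
\label{cgo}
\end{equation}

Write $V_j=v_j\mu_j$ with $|v_j|=1$. Along our sequence $\limsup\|[G_j]_{\mu_j}\|<1$. So for large $\tau$ the equation
$$
\big(I+[G_j]_{\mu_j}v_j\big)\,g_j=-[G_j]_{\mu_j}(v_jf_j)
$$
has a solution $g_j\in{\rm L}_2(\mu_j)$, and $\|g_j\|\to0$ by the second estimate in (\ref{main}). The function $\phi_j=-\Op(G_j)\big((f_j+g_j)V_j\big)$ belongs to $H^1(\mathbb T)$, and its restriction to ${\rm L}_2(\mu_j)$ equals $g_j$. It therefore solves (\ref{cgo}).

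Next write $V_j=\tilde v_j\mu$ with $|\tilde v_j|\leqslant1$. Then
$$
\|\phi_j\|_{{\rm L}_2(\mu)}\leqslant\big\|[G_j]_\mu(\tilde v_jf_j)\big\|+\big\|[G_j]_\mu\big\|\,\|g_j\|_{{\rm L}_2(\mu_j)}\ \longrightarrow\ 0 .
$$
Consequently
$$
u_1u_2=e^{2i\theta t}(f_1+\phi_1)(f_2+\phi_2)\ \longrightarrow\ e^{i\kappa\cdot x}\quad\mbox{in }{\rm L}_1(\mu).
$$
Passing to the limit in (\ref{orth}) we get $\int e^{i\kappa\cdot x}\,d(V_1-V_2)=0$. As $\kappa$ is arbitrary, $V_1=V_2$.

\bigskip

\begin{center}
\bf References
\end{center}

\begin{enumerate}
\item
Thomas L. E. \, Time dependent approach to scattering from impurities in a crystal // Comm. Math. Phys., 1973, V.33, P.335-343.
\item
Sylvester J., Uhlmann G. \, A global uniqueness theorem for an inverse boundary value problem // Ann. of Math., 1987, V.125, P.153-169.
\item
Birman M. Sh., Suslina T. A. \, Periodic magnetic Hamiltonian with variable metric. The problem of absolute continuity // St. Petersburg Math. J., 2000, V.11, P.203-232.
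\item
Kuchment P. \, An overview of periodic elliptic operators // Bull. Amer. Math. Soc., 2016, V.53, P.343-414.
\item
Shen Z. \, On absolute continuity of the periodic Schr\"odinger operators // Int. Math. Res. Notices, 2001, No.1, P.1-31.
\item
Shen Z. \, Absolute continuity of periodic Schr\"odinger operators with potentials in the Kato class // Illinois J. Math., 2001, V.45, P.873-893.
\item
Shen Z. \, The periodic Schr\"odinger operators with potentials in the Morrey class // J. Funct. Anal., 2002, V.193, P.314-345.
\item
Danilov L. I. \, On absolute continuity of the spectrum of three- and four-dimensional periodic Schr\"odinger operators // J. Phys. A, 2010, V.43, 215201.
\item
Nachman A. I. \, Inverse scattering at fixed energy // Mathematical Physics X, Springer-Verlag, 1992, P.434-441.
\item
Chanillo S. \, A problem in electrical prospection and an $n$-dimensional Borg--Levinson theorem // Proc. Amer. Math. Soc., 1990, V.108, P.761-767.
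\item
Haberman B. \, Uniqueness in Calder\'on's problem for conductivities with unbounded gradient // Comm. Math. Phys., 2015, V.340, P.639-659.
\item
Caro P., Garc\'{\i}a A. \, Scattering with critically-singular and $\delta$-shell potentials // Comm. Math. Phys., 2020, V.379, P.543-587.
\item
Sawyer E. T. \, Unique continuation for Schr\"odinger operators in dimension three or less // Ann. Inst. Fourier, 1984, V.34, No.3, P.189-200.
\item
Sawyer E., Wheeden R. L. \, Weighted inequalities for fractional integrals on Euclidean and homogeneous spaces // Amer. J. Math., 1992, V.114, P.813-874.
\item
Wolff T. H. \, Unique continuation for $|\Delta u|\leqslant V|\nabla u|$ and related problems // Rev. Mat. Iberoamericana, 1990, V.6, P.155-200.
\item
Ruiz A., Vega L. \, Unique continuation for Schr\"odinger operators with potential in Morrey spaces // Publ. Mat., 1991, V.35, P.291-298.
\item
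Kinzebulatov D., Shartser L. \, Unique continuation for Schr\"odinger operators. Towards an optimal result // J. Funct. Anal., 2010, V.258, P.2662-2681.
\item
Kato T. \, Wave operators and similarity for some non-selfadjoint operators // Math. Ann., 1966, V.162, P.258-279.
\item
Kenig C. E., Ruiz A., Sogge C. D. \, Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators // Duke Math. J., 1987, V.55, P.329-347.
\item
H\"ahner P. \, A periodic Faddeev-type solution operator // J. Differential Equations, 1996, V.128, P.300-308.
\item
Mattila P. \, Geometry of sets and measures in Euclidean spaces, Cambridge Univ. Press, 1995.
\item
Filonov N., Sobolev A. V. \, Absence of the singular continuous component in spectra of analytic direct integrals // J. Math. Sci., 2006, V.136, P.3826-3831.
\end{enumerate}

\end{document}
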